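\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathbf M}
\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Plane-like minimizers in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study area-minimizing integral currents of arbitrary dimension $d$ for a periodic metric on $\R^n$. We prove that there are always entire minimizers asymptotic to a plane. Their asymptotic planes include one transversal to any given $(n-d)$-dimensional subspace, so there are at least $n$ of them. This was known for geodesics and for hypersurfaces.

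We then show that the bounded distance property of codimension one can be lost completely. For $d\ge2$ and $n\ge 2d+3$ we construct a periodic metric, H\"older continuous of every exponent less than one, for which no entire minimizer with Euclidean volume growth stays at bounded distance from any plane.
\end{abstract}

\maketitle

\tableofcontents

\section*{Set up and notation}

We fix integers $1\le d\le n-1$ and write $\T^n=\R^n/\Z^n$. A \emph{plane} is a $d$-dimensional linear subspace of $\R^n$. If $P$, $Q$ are planes with unit $d$-vectors $\vec P$, $\vec Q$, then
$$J(P,Q):=|\langle\vec P,\vec Q\rangle|$$
is the Jacobian of the orthogonal projection of $Q$ on $P$. Balls $B_r(x)$ are open and Euclidean. In $\R^d$, cubes have sides parallel to the axes, and $C_s(y)$ is the open cube of side $s$ centered at $y$. We put $dy=dy_1\wedge\dots\wedge dy_d$, and we let $dy_{\hat\imath}$ be the constant $(d-1)$-form with $dy_j\wedge dy_{\hat\imath}=\delta_{ij}\,dy$.

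Unless otherwise stated, currents are $d$-dimensional and rectifiable, with integer multiplicities, locally finite mass and locally finite boundary mass. Such a current is \emph{integral} if it has compact support, and is a \emph{cycle} if it has no boundary. We write $\|T\|$, $\vec T$ and $\M(T)$ for the Euclidean mass measure, orientation and mass of $T$, and $T_r$ for the image of $T$ under $x\mapsto x/r$.

We use the following parts of the theory of [FF60], numbered as in [S83]: the homotopy formula (26.22), the Constancy Theorem (26.27), the Compactness Theorem (27.3), slicing (\S28), the Isoperimetric Inequality (30.1), and the equivalence of weak and local flat convergence under local mass bounds (31.2).

\section{Statement of results}

Let $\Phi:\R^n\times\bigwedge_d\R^n\to[0,+\infty)$ satisfy the following assumptions:
\begin{itemize}
\item $\Phi$ is continuous, and $\Z^n$-periodic in the first variable;
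\item $\Phi(x,\cdot)$ is a norm for every $x$;
\item $\lambda|\xi|\le\Phi(x,\xi)\le\Lambda|\xi|$, for some $0<\lambda\le\Lambda$.
\end{itemize}
The main example is the area integrand $\Phi(x,\xi)=|\xi|_{g(x)}$ of a continuous periodic Riemannian metric $g$. The energy of a current $T$ is given by
$$\mu_T:=\Phi(x,\vec T)\,\|T\|,\qquad \F(T):=\mu_T(\R^n).$$
For open $U$, the map $T\mapsto\mu_T(U)$ is lower semicontinuous under weak convergence with local mass bounds (see Theorem 2.38 in [AFP00]).

We call $T$ a \emph{minimizer} if $\mu_T(B)\le\mu_{T+Z}(B)$ for every ball $B$ and every integral cycle $Z$ supported in $B$. An \emph{entire minimizer} is a minimizer which is a nonzero cycle.

\begin{defn}
An entire minimizer $T$ is \emph{plane-like} if $\spt T$ lies at bounded distance from a plane and $\|T\|(B_r(0))=O(r^d)$ as $r\to+\infty$.

It is \emph{asymptotically flat}, with plane $Q$, multiplicity $m\ge1$ and density $\theta$, if $\dist(x,Q)=o(|x|)$ as $x\to\infty$ in $\spt T$ and, for a suitable orientation of $Q$,
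$$T_r\rightharpoonup m\cur Q\qquad\mbox{and}\qquad r^{-d}\mu_T(r\,\cdot\,)\rightharpoonup\theta\,\cH^d\res Q\qquad\mbox{as $r\to+\infty$.}$$
\end{defn}

Such objects are well understood in the two extreme dimensions. For $d=n-1$ there are plane-like minimizers in every direction: see [H32] for $n=2$, [M86] and [B89] for graphs, and [CL01] in general. The proofs rest on the fact that hypersurfaces can be ordered. For $d=1$, Hedlund's metric on $\T^3$ shows that most directions may be missing [H32], but there are always minimal geodesics in $n$ independent asymptotic directions (see [B90], and also [Ma91]).

The problem we address is what remains true for $2\le d\le n-2$. In this range there is neither an order nor a geodesic flow. One can minimize mass in a real homology class of $\T^n$, which gives the stable norm (see [F74], and [MNS26] for recent rigidity results). But the minimizers are then only normal currents, and these need not split into integral ones [Z88]. Entire curves have been found in tame almost complex tori [B98], and plane-like ones in a perturbative regime [M95]. For a general metric, as far as we know, it was open whether even one asymptotically flat minimizer exists, and whether a plane-like one must exist. We answer the first question in the positive and the second, for H\"older metrics, in the negative.

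The directions that we find are selected by the following quantity. Fix a plane $P$, identify it isometrically with $\R^d$, and let $\pi$ be the orthogonal projection on it. For an open cube $I\subset P$, let $\cS(I)$ be the class of currents in the open set $\pi^{-1}(I)$ which have finite mass, bounded support, and no boundary in $\pi^{-1}(I)$. By the Constancy Theorem, each $S\in\cS(I)$ has a \emph{degree} $m\in\Z$, defined by
$$S(\varphi\,dy)=m\int\varphi\,dy\qquad\mbox{for $\varphi\in C_c(I)$.}$$
We say that a current \emph{covers} $I$ if its restriction to $\pi^{-1}(I)$ belongs to $\cS(I)$ and has nonzero degree. We set
\begin{equation}\label{defa}
a(s):=\inf\big\{s^{-d}\F(S):\ y\in P,\ S\in\cS(C_s(y))\mbox{ of nonzero degree}\big\}.
\end{equation}
We will see that $\kappa(P):=\lim_{s\to+\infty}a(s)$ exists and lies in $[\lambda,\Lambda]$. It is the least energy per unit of projected area.

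\begin{thm}\label{main}
For every plane $P$ there is an asymptotically flat entire minimizer whose plane $Q$, multiplicity $m$ and density $\theta$ satisfy
\begin{equation}\label{opt}
\theta=\kappa(P)\,J(P,Q)\qquad\mbox{and}\qquad J(P,Q)\ge m\lambda/\Lambda.
\end{equation}
Any asymptotically flat entire minimizer, with plane $Q'$ and density $\theta'$, satisfies $\theta'\ge\kappa(P)\,J(P,Q')$.
\end{thm}

For $d=1$, the number $1/\kappa(P)$ is the dual stable norm of $dy$, and we recover the minimal geodesics that [B90] and [Ma91] attach to a cohomology class. Thus this part of Aubry--Mather theory extends to decomposable classes of every degree. In particular:

\begin{cor}\label{count}
Let $\mathcal Q$ be the set of planes of the asymptotically flat entire minimizers. For every subspace $N$ of dimension $n-d$ there is $Q\in\mathcal Q$ with $N\oplus Q=\R^n$. Moreover, $\mathcal Q$ has at least $n$ elements.
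\end{cor}

By \eqref{opt}, the multiplicity is one if $\Lambda<2\lambda$. Also, if $\Lambda/\lambda$ is close to $1$, then every plane is close to one in $\mathcal Q$, with no arithmetic condition.

The proof of Theorem \ref{main} uses a density estimate and an energy count to find large regions that the minimizer avoids, a technique taken from [CL01] (see also [CC95]). Here the count is made against the sharp constant $\kappa(P)$. It forces the minimizer to be a single sheet at large scales, and this replaces the order. The slope is then fixed by averaging over translations and applying an ergodic theorem, as is done for curves in [Ma91].

Our second result says that ``asymptotically flat'' cannot be replaced by ``plane-like'', even if one is free to choose the direction.

\begin{thm}\label{none}
Let $d\ge2$ and $n\ge2d+3$. There is a periodic Riemannian metric on $\R^n$, of class $C^{0,\alpha}$ for every $\alpha<1$, whose $d$-dimensional area has no plane-like entire minimizer.
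\end{thm}

As in [H32], we make the metric cheap along a few disjoint sets. In Hedlund's example these are closed curves, and their lifts are plane-like. Ours are laminations whose leaves all oscillate without bound, but so slowly that the oscillations cannot be used to save area. This is where $d\ge2$ is needed.

For smooth metrics we prove a weaker statement, valid in every codimension greater than one.

\begin{thm}\label{smooth}
Let $n-d\ge2$. There are a smooth periodic Riemannian metric on $\R^n$ and a plane $P$ such that no asymptotically flat entire minimizer satisfying \eqref{opt} is plane-like.
\end{thm}

\begin{rem}
We do not know whether the metric in Theorem \ref{none} can be taken smooth, nor whether the planes in $\mathcal Q$ always span $\bigwedge_d\R^n$.
\end{rem}

\section{Proof of Theorem \ref{main}}

We fix $P$, write $\kappa=\kappa(P)$, and use orthonormal coordinates $x=(y,z)\in\R^d\times\R^{n-d}$ in which $\pi(x)=y$. We keep the name $\Z^n$ for the lattice of periods.

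\subsection{Density estimate and compactness}
The two lemmas of this subsection are classical. Both rely on the following consequence of minimality: if $T$ is a minimizer, $T\res A$ is integral, and $S$ is an integral current with the same boundary, then
\begin{equation}\label{compare}
\F(T\res A)\le\F(S).
\end{equation}

\begin{lemma}\label{density}
There is $c_0=c_0(n,\lambda,\Lambda)>0$ such that $\mu_T(B_r(x))\ge c_0r^d$ whenever $T$ is a minimizer, $x\in\spt T$ and $B_r(x)\cap\spt\partial T=\emptyset$.
\end{lemma}

\begin{proof}
The function $v(t)=\|T\|(B_t(x))$ is positive and nondecreasing. For almost every $t<r$, the current $T\res B_t(x)$ is integral and its boundary has mass at most $v'(t)$. If $d\ge2$, the Isoperimetric Inequality and \eqref{compare} give $v\le C(v')^{d/(d-1)}$, that is, $(v^{1/d})'\ge c>0$. If $d=1$, the boundary is nonzero by \eqref{compare}, so $v'\ge1$. In both cases we integrate in $t$.
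\end{proof}

\begin{lemma}\label{closure}
Let $T^k$ be minimizers with locally bounded masses, such that $\spt\partial T^k$ leaves every compact set. Then a subsequence converges to a cycle $T$ which is a minimizer.
\end{lemma}

\begin{proof}
The limit exists by the Compactness Theorem. Let $Z$ be an integral cycle. By flat convergence and slicing, along a further subsequence there are a ball $B\supset\spt Z$ and integral currents $E^k$ such that $T\res B$ and $T^k\res B$ are integral, $\partial E^k=\partial((T-T^k)\res B)$ and $\M(E^k)\to0$. By \eqref{compare},
$$\mu_{T^k}(B)\le\F(T\res B+Z-E^k)\le\mu_{T+Z}(B)+\Lambda\M(E^k).$$
We conclude by lower semicontinuity.
\end{proof}

\subsection{Minimizers of almost least energy}

\begin{lemma}\label{kappa}
We have $\lambda\le a(s)\le\Lambda$ and $\lim_{s\to+\infty}a(s)=\sup_sa(s)$.
\end{lemma}

\begin{proof}
A current covering $I$ has mass at least $|I|$, and $\cur I$ covers $I$. This gives the bounds. A cube of side $t\ge s$ contains $\lfloor t/s\rfloor^d$ disjoint open cubes of side $s$, and a current that covers it covers each of them. Hence $a(t)\ge(1-s/t)^da(s)$, and the claim follows.
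\end{proof}

\begin{lemma}\label{approx}
There are open cubes $I_k$ of side $k$ and integral minimizers $T^k$ covering $I_k$ with $\F(T^k)\le(\kappa+o(1))k^d$.
\end{lemma}

\begin{proof}
Take a competitor for $a(k+1)$ of energy at most $(\kappa+1/k)(k+1)^d$. Its restriction over a suitable concentric cube, of side between $k$ and $k+1$, is an integral current $S$. It covers the concentric cube $I_k$ of side $k$.

By compactness and lower semicontinuity, $\F$ has a minimum point $T^k$ among the currents with boundary $\partial S$. This is a minimizer of finite mass, so its support is bounded by Lemma \ref{density}. Now $\pi_\#(T^k-S)$ is a compactly supported $d$-cycle in $\R^d$, hence it is zero. Thus $T^k$ covers $I_k$.
\end{proof}

The next lemma is the main geometric step. A sheet of nonzero degree uses up almost all of the available energy, and what is left does not suffice for a second sheet far from it.

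\begin{lemma}\label{confine}
There are $\e,s_0,C_0>0$ with the following property. If $s\ge s_0$ and $T$ is a minimizer which covers $C_s(y)$ and satisfies
$$\mu_T\big(\pi^{-1}(C_s(y))\big)\le(\kappa+\e)s^d,$$
then
$$\diam\big(\spt T\cap\pi^{-1}(C_{s/2}(y))\big)\le C_0s.$$
\end{lemma}

\begin{proof}
Choose $\e\in(0,\lambda)$ and $\eta\in(0,1/4)$ with $2\e+d\Lambda\eta<8^{-d}c_0$. Choose $s_0$ so that $a(t)\ge\kappa-\e$ for $t\ge s_0/2$. Let
$$I'=C_{(1-\eta)s}(y),\qquad E=\spt T\cap\pi^{-1}(I').$$
Take a maximal family of points $x_1,\dots,x_N\in E$ at mutual distance at least $\eta s$. The balls $B_{\eta s/2}(x_i)$ are disjoint and lie in $\pi^{-1}(C_s(y))$. By Lemma \ref{density},
$$N\le N_0:=2\Lambda c_0^{-1}(2/\eta)^d.$$

Let $W_1,W_2,\dots$ be the connected components of $\bigcup_iB_s(x_i)$. They cover $E$, and each has diameter at most $2N_0s$. The sets $E\cap W_j$ are open and closed in $E$, so $T\res(E\cap W_j)\in\cS(I')$. The degrees of these currents add up to that of $T$. One of them, say the first, is therefore nonzero, and \eqref{defa} gives
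$$\mu_T(E\cap W_1)\ge(\kappa-\e)(1-\eta)^ds^d.$$
Consequently,
\begin{equation}\label{left}
\mu_T(E\setminus W_1)\le(2\e+d\Lambda\eta)s^d<c_0(s/8)^d.
\end{equation}
Suppose that $x\in E\setminus W_1$ and $\pi(x)\in C_{s/2}(y)$. Then $B_{s/8}(x)\subset\pi^{-1}(I')$. This ball also lies in one of the balls $B_s(x_i)$, so it does not meet $W_1$. Lemma \ref{density} now contradicts \eqref{left}. The claim follows with $C_0=2N_0$.
\end{proof}

\subsection{Choice of the base points}
For a current $T$ such that $\pi$ is proper on $\spt T$, we define measures on $\R^d$ by
$$\nu_T:=\pi_\#\mu_T,\qquad \int\varphi\,d\sigma_T^{li}:=T(\varphi(y)\,dz_l\wedge dy_{\hat\imath}),$$
where $1\le l\le n-d$ and $1\le i\le d$. Note that $\lambda|\sigma^{li}_T|\le\nu_T$. We say that a signed Radon measure $\sigma$ on $\R^d$ has \emph{mean} $c$ if
$$\lim_{r\to+\infty}r^{-d}\int\varphi(y/r)\,d\sigma=c\int\varphi\,dy\qquad\mbox{for all $\varphi\in C_c(\R^d)$.}$$
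Translating a nonnegative measure does not affect the existence or the value of its mean.

We need the ergodic theorem of [NZ79], in the form of Corollary 10.19 in [K02]. Let $\nu$ be a stationary random nonnegative Radon measure on $\R^d$ with finite intensity. Then there is a random variable $\bar\nu$, whose expectation is that intensity, such that $\nu(G_j)/|G_j|\to\bar\nu$ almost surely for each increasing sequence of bounded convex sets $G_j$ whose inradii tend to infinity.

It follows that $\nu$ has mean $\bar\nu$ almost surely. Indeed, we may take $G_j=jG$, where $G$ is a half-open box with rational vertices, one of which is the origin. By inclusion and exclusion, the convergence extends to all rational half-open boxes. Approximation by step functions then gives it for $\varphi\in C_c(\R^d)$ and integer $r$. The uniform continuity of $\varphi$ gives it for real $r$.

\begin{lemma}\label{select}
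Along a subsequence, there are $y_k\in I_k$ with $\dist(y_k,\partial I_k)\to+\infty$ such that the translates by $-y_k$ of $\nu_{T^k}$ and $\sigma^{li}_{T^k}$ converge weakly to measures $\nu$ and $\sigma^{li}$. These measures have means, and the mean of $\nu$ is at most $\kappa$.
\end{lemma}

\begin{proof}
Consider the finite tuple of nonnegative measures formed by $\nu_{T^k}$ and all the $\nu_{T^k}+\lambda\sigma^{li}_{T^k}$. The space of such tuples, with the vague topology, is Polish, and translations act on it continuously. Let $\mathbf P_k$ be the law of the translate of our tuple by $-y$, with $y$ uniformly distributed in $I_k$.

For every bounded Borel set $A$, Fubini's Theorem gives
\begin{equation}\label{intensity}
k^{-d}\int_{I_k}\nu_{T^k}(y+A)\,dy\le k^{-d}|A|\,\F(T^k)\le(\kappa+o(1))|A|.
\end{equation}
The other entries are at most $2\nu_{T^k}$. Hence the laws $\mathbf P_k$ are tight, and a subsequence converges to some $\mathbf P$. This law is stationary, because $k^{-d}|I_k\triangle(I_k+b)|\to0$ for every $b$. By \eqref{intensity} with $A$ open, its first entry has intensity at most $\kappa$.

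By the ergodic theorem, the support of $\mathbf P$ contains a tuple whose entries all have means, the first of which is at most $\kappa$. Each open neighborhood $U$ of this tuple satisfies $\liminf_k\mathbf P_k(U)>0$. On the other hand, the proportion of points of $I_k$ within a fixed distance from $\partial I_k$ tends to zero. A diagonal choice gives the points $y_k$.
\end{proof}

\subsection{The entire minimizer}
Since $T^k$ covers $I_k$, there is $x_k\in\spt T^k$ with $\pi(x_k)=y_k$. We translate $T^k$ by a vector of $\Z^n$ which brings $x_k$ into $B_{\sqrt n}(0)$, and we keep the same names. Along a subsequence the points $x_k$ converge. After translating $\nu$ and $\sigma^{li}$ by a fixed vector, we thus have
$$\nu_{T^k}\rightharpoonup\nu,\qquad\sigma^{li}_{T^k}\rightharpoonup\sigma^{li},$$
and each fixed cube is covered by $T^k$ for large $k$. The degrees are bounded, since $\nu_{T^k}$ is locally bounded. Passing to a subsequence, and reversing the orientation if needed, we may assume that they all equal some $m\ge1$. By Lemma \ref{closure}, we may also assume that $T^k$ converges to a cycle $T$ which is a minimizer.

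No part of $T^k$ escapes to infinity in the $z$-direction. Indeed, fix a large $s$. The $\nu$-measure of the closure of $C_s(0)$ is less than $(\kappa+\e)s^d$. So Lemma \ref{confine} applies to $T^k$ for large $k$, and gives
$$\spt T^k\cap\pi^{-1}(C_{s/2}(0))\subset B_{C_0s+\sqrt n}(0).$$
It follows that $\pi$ is proper on $\spt T$, that $T$ covers every cube with degree $m$, and that
$$\nu_T\le\nu,\qquad\sigma_T^{li}=\sigma^{li}.$$
In particular, $T$ is an entire minimizer. Combining $\nu_T\le\nu$ with \eqref{defa}, we obtain
\begin{equation}\label{exact}
\lim_{r\to+\infty}r^{-d}\nu_T(rI)=\kappa|I|\qquad\mbox{for every open cube $I$.}
\end{equation}

\subsection{Blow-down}
By \eqref{exact} and Lemma \ref{confine}, for every $y\in\R^d$ and $s>0$ we have
\begin{equation}\label{lip}
\diam\big(\spt T_r\cap\pi^{-1}(C_{s/2}(y))\big)\le C_0s\qquad\mbox{for all large $r$.}
\end{equation}
Moreover, $\spt T_r$ meets every fiber of $\pi$, and its distance from the origin tends to zero.

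Any sequence $r\to+\infty$ has a subsequence along which $\spt T_r$ converges locally to a closed set. By \eqref{lip}, this set meets every fiber and is the graph of a Lipschitz map $u:\R^d\to\R^{n-d}$ with $u(0)=0$. Also, along this subsequence,
\begin{equation}\label{unif}
\sup\{|z-u(y)|:\ (y,z)\in\spt T_r,\ |y|\le R\}\to0\qquad\mbox{for every $R$.}
\end{equation}
Let $\varphi\in C^\infty_c(\R^d)$. Since $T_r$ is a cycle and $\pi$ is proper on its support,
$$0=T_r\big(d(\varphi\,z_l\,dy_{\hat\imath})\big)=T_r(z_l\,\partial_i\varphi\,dy)+T_r(\varphi\,dz_l\wedge dy_{\hat\imath}).$$
By \eqref{exact} and \eqref{unif}, the first term tends to $m\int u_l\,\partial_i\varphi$. The second tends to $c_{li}\int\varphi$, where $c_{li}$ is the mean of $\sigma^{li}$. Hence $\partial_iu_l=c_{li}/m$. So $u$ is linear and does not depend on the subsequence.

Let $Q$ be the graph of $u$. Then \eqref{unif} holds as $r\to+\infty$, which gives $\dist(x,Q)=o(|x|)$ on $\spt T$. Any limit of $T_r$ is a cycle supported in $Q$ with degree $m$ over $P$, so it equals $m\cur Q$ by the Constancy Theorem. Any limit of $r^{-d}\mu_T(r\,\cdot\,)$ is carried by $Q$ and projects to $\kappa\,dy$, so it equals $\kappa J(P,Q)\,\cH^d\res Q$. Thus $T$ is asymptotically flat with $\theta=\kappa J(P,Q)$. The lower semicontinuity of mass gives $\lambda m\le\theta\le\Lambda J(P,Q)$, and \eqref{opt} is proved.

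Finally, let $T'$ be asymptotically flat with plane $Q'$ and density $\theta'$. We may assume that $J(P,Q')>0$. Then $T'$ covers every cube, and $r^{-d}\nu_{T'}(C_r(0))\to\theta'/J(P,Q')$. By \eqref{defa}, this limit is at least $\kappa$. This completes the proof of Theorem \ref{main}.

\section{Proof of Corollary \ref{count}}

The first claim is Theorem \ref{main} with $P=N^\perp$.

Suppose now that $\mathcal Q\subset\{Q_1,\dots,Q_{n-1}\}$. Take a subspace $N'$ of dimension $n-d-1$ containing a nonzero vector of each of $Q_1,\dots,Q_{n-d-1}$. For each of the remaining $d$ planes $Q_j$, choose a hyperplane containing $N'+Q_j$. The intersection of these hyperplanes contains a subspace $N\supset N'$ of dimension $n-d$. No $Q_j$ is a complement of $N$, which contradicts the first claim.

\section{Proof of Theorem \ref{none}}

\subsection{Calibrated limits}
This subsection applies to any $\Phi$, $d$ and $n$. Let $T$ be a plane-like entire minimizer, at bounded distance from the oriented plane $Q$. Let $p$ be the orthogonal projection on $Q$, and let $D_R\subset Q$ be the dilation by $R$ of a closed unit cube centered at the origin. By the Constancy Theorem, $p_\#T=m\cur Q$ for some $m\in\Z$.

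If $\omega$ is a continuous periodic $d$-form with $\omega\le\Phi$, we consider the nonnegative measure
$$\delta_T:=\big(\Phi(x,\vec T)-\omega(\vec T)\big)\|T\|.$$

\begin{lemma}\label{limit}
Suppose that $m\ne0$ and $\delta_T(p^{-1}(D_{R_k}))=o(R_k^d)$ for some $R_k\to+\infty$. Then there is a nonzero cycle $T'$, supported at bounded distance from $Q$, with $\delta_{T'}=0$.
\end{lemma}

\begin{proof}
Choose positive $\e_k\to0$ with $\delta_T(p^{-1}(D_{R_k}))\le\e_kR_k^d$. The restriction of $p_\#(\mu_T+\e_k^{-1}\delta_T)$ to $D_{R_k}$ has mass $O(R_k^d)$. By the Hardy--Littlewood maximal inequality in $Q$, there are points $x_k\in D_{R_k/2}$ and a constant $C$ such that
$$(\mu_T+\e_k^{-1}\delta_T)(B_r(x_k))\le Cr^d\qquad\mbox{for all $r\le R_k/4$.}$$
We translate $T$ by vectors of $\Z^n$ which bring $x_k$ into $B_{\sqrt n}(0)$. The translates have locally bounded masses and lie at uniformly bounded distance from $Q$. A subsequence converges to a cycle $T'$ with $p_\#T'=m\cur Q\neq0$. By lower semicontinuity, $\delta_{T'}=0$.
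\end{proof}

\subsection{An unbounded height function}
From now on $d\ge2$ and $n\ge2d+3$. For functions on $\Z^d$ we write $\Delta_iH(j)=H(j+e_i)-H(j)$.

The function below is made of logarithmic peaks, which are the classical obstruction to $L^\infty$ estimates for differential operators (compare [LM64]). We round a bounded flow to an integer one, as is done for instance in [MU17].

\begin{lemma}\label{height}
There are a function $H:\Z^d\to\Z$ and bounded functions $W^i_l:\Z^d\to\Z$, for $1\le i,l\le d$, such that:
\begin{itemize}
\item[(i)] $\Delta_iH=\sum_l\Delta_lW^i_l$ for every $i$;
\item[(ii)] the oscillation of $H$ on a cube of side $r$ tends to $+\infty$ and is $o(r)$ as $r\to+\infty$, uniformly in the position of the cube.
\end{itemize}
\end{lemma}

\begin{proof}
If $\psi=\psi(|y|)$ is smooth and constant near the origin, then
\begin{equation}\label{radial}
\partial_i\psi=\Div\left(-\frac{|y|\,\psi'(|y|)}{d-1}\Big(e_i-\frac{y_i\,y}{|y|^2}\Big)\right).
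\end{equation}
Set $L_0=1$. For $k\ge1$ we define, inductively,
$$A_k=k+1+\sum_{l<k}A_l,\qquad\e_k=\frac{2^{-k}}{\sqrt d\,L_{k-1}}.$$
Since $\int^{+\infty}dr/r$ diverges, there is a smooth radial function $\psi_k$, supported in some ball $B_{R_k}(0)$, with
$$0\le\psi_k\le A_k,\qquad\psi_k=A_k\mbox{ on $B_1(0)$},\qquad|r\psi_k'(r)|\le\e_k.$$
We choose an integer $L_k\ge L_{k-1}+4(R_k+k)$ and put
$$h_k(y)=\sum_{j\in\Z^d}\psi_k\big(y-L_kj-\tfrac12L_ke_1\big),\qquad h=\sum_{k\ge1}h_k.$$
The terms of $h_k$ have disjoint supports, and $h_k=0$ on $B_k(0)$. Thus $h$ is smooth and $|\nabla h|\le1$. By \eqref{radial}, $\partial_ih=\Div Y^i$ for smooth vector fields with $|Y^i|\le1$.

On a cube of side $L_k$, the oscillation of $h_k$ is $A_k$. That of $\sum_{l<k}h_l$ is at most $\sum_{l<k}A_l$, and that of $\sum_{l>k}h_l$ is at most $1$. So the oscillation of $h$ is at least $k$. On a cube of side $r$, it is at most $\sum_{l\le k}A_l+2^{-k}r$ for every $k$. Hence $H(j):=\lfloor h(j)\rfloor$ satisfies (ii).

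Let $F_l(j)$ be the face $\{y_l=j_l\}$ of $j+[0,1]^d$. The bounded real functions
$$V^i_l(j)=\int_{F_l(j)}Y^i_l+\delta_{il}\Big(H(j)-\int_{F_i(j)}h\Big)$$
satisfy $\sum_l\Delta_lV^i_l=\Delta_iH$, by the Divergence Theorem. The matrix of this linear system is the incidence matrix of a directed graph, so it is totally unimodular, and the right hand side is integer. Therefore every finite subsystem has an integer solution with $\lfloor V^i_l\rfloor\le W^i_l\le\lceil V^i_l\rceil$. A diagonal argument gives (i).
\end{proof}

The integers $\Delta_iH(j)$ and $W^i_l(j)$ form a \emph{label} at the site $j$, taken from a finite alphabet. Let $X$ be the closure of the set of translates of this labelling, in the product topology. It is compact and totally disconnected, and $\Z^d$ acts on it by $(\tau_jw)(\cdot)=w(\cdot+j)$.

Each $w\in X$ determines a function $H_w:\Z^d\to\Z$ with $H_w(0)=0$, for which (i) and (ii) still hold. Let $\chi:\R\to\R$ be smooth and nondecreasing, with $\chi(t+1)=\chi(t)+1$ and $\chi=0$ near $0$. We extend $H_w$ multilinearly to each lattice cube and set
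$$u_w(y):=H_w(\chi(y_1),\dots,\chi(y_d)).$$
The functions $u_w$ are smooth, with uniformly bounded first and second derivatives. They are all unbounded, and their growth is uniformly sublinear.

\subsection{The laminations}
We first encode $w$ by a real number. We identify the alphabet with $\{0,\dots,N-1\}$, list $\Z^d=\{j_1,j_2,\dots\}$ by nondecreasing maximum norm, and put
$$\iota(w)=\sum_{k\ge1}w(j_k)(N+1)^{-k}\in[0,1].$$
If $w$ and $w'$ first differ at $j_k$, then $|\iota(w)-\iota(w')|$ is comparable to $(N+1)^{-k}$. A site of norm $r$ has index $(1+o(1))(2r)^d$. Hence, for all $j\in\Z^d$ and $\alpha\in(0,1)$,
\begin{equation}\label{holder}
|\iota(\tau_jw)-\iota(\tau_jw')|\le C_{j,\alpha}\,|\iota(w)-\iota(w')|^\alpha.
\end{equation}

In the rest of this section, $I$ and $J$ denote subsets of $\{1,\dots,n\}$ with $d$ elements. Choose $\beta\in(0,1/2)$ and numbers $c_I$ such that the intervals $[c_I,c_I+\beta]$ are disjoint in $\R/\Z$. Let $b:\R^d\to[0,1]$ be smooth and positive exactly on $(0,1)^d$. For $0\le l\le d$, we set
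$$a_l=\frac{l}{d+1}(1,\dots,1),\qquad\gamma_{w,l}(y)=\beta\sum_{j\in\Z^d}b(y-j-a_l)\,\iota(\tau_jw).$$
At most one term of this sum is nonzero at each point. For every $y$ there is an $l$ such that $y-a_l$ has no integer coordinate. By periodicity and compactness,
\begin{equation}\label{read}
\inf_y\,\max_{j,l}\,b(y-j-a_l)>0.
\end{equation}

Given $I$, we write $y$ for the coordinates with index in $I$, and $z_1,\dots,z_{n-d}$ for the others. We define
$$\Psi_w=(u_w,\gamma_{w,0},\dots,\gamma_{w,d},0,\dots,0)+(c_I,\dots,c_I)\in\R^{n-d}.$$
The \emph{leaves} of $\cL_I$ are the graphs $z=\Psi_w(y)+v$, with $w\in X$ and $v\in\Z^{n-d}$, and $\cL_I\subset\R^n$ is their union. This set is $\Z^n$-invariant, because $\Psi_w(y+j)-\Psi_{\tau_jw}(y)$ is a constant integer vector. We use the same name for its image in $\T^n$.

\begin{lemma}\label{lamination}
The map $(y,w,v)\mapsto(y,\Psi_w(y)+v)$ is a proper continuous injection of $\R^d\times X\times\Z^{n-d}$ in $\R^n$. The slope $D\Psi_w(y)$, as a function on $\cL_I$, is of class $C^{0,\alpha}$ for every $\alpha<1$. The sets $\cL_I$ are pairwise disjoint.
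\end{lemma}

\begin{proof}
Continuity and properness are clear. A point of $\cL_I$ determines $y$ and the numbers $\gamma_{w,l}(y)\in[0,\beta]$. By \eqref{read}, it determines $\iota(\tau_jw)$ for some $j$ depending only on $y$. So it determines $w$, and then $v$.

Consider two points of $\cL_I$ at small distance $t$, with parameters $(y,w,v)$ and $(y',w',v')$. We may assume that $y\in[0,1]^d$. Then $|\gamma_{w,l}(y)-\gamma_{w',l}(y)|\le Ct$ for all $l$. By \eqref{read} and \eqref{holder}, we get $|\iota(\tau_jw)-\iota(\tau_jw')|\le C_\alpha t^\alpha$ for all $j$ in a fixed bounded set. In particular $u_w=u_{w'}$ near $y$ if $t$ is small. It follows that $|D\Psi_w(y)-D\Psi_{w'}(y')|\le C_\alpha t^\alpha$.

On $\cL_I$, every coordinate other than $y$ and $z_1$ lies in $[c_I,c_I+\beta]$ modulo $1$. Since $n>2(d+1)$, some coordinate is confined in this way on both $\cL_I$ and $\cL_J$. So these sets are disjoint for $I\ne J$.
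\end{proof}

The next lemma says that the oscillations of the leaves are invisible to $d$-dimensional cohomology. The complex in its proof is of the type introduced in [AP98] for tilings.

\begin{lemma}\label{cohomology}
There is a neighborhood $U_I$ of $\cL_I$ in $\T^n$ on which $dx_J$ is exact for every $J\ne I$.
\end{lemma}

\begin{proof}
On a small neighborhood, the coordinates $z_2,\dots,z_{n-d}$ are single-valued. So we only need to consider the forms $dz_1\wedge dy_{\hat\imath}$.

Let $K$ be the following finite cell complex. Its cells are the faces of the cubes of $\Z^d$, with their vertices labelled as in some $w\in X$, taken up to integer translations. Each cell is attached to its faces, which carry the restricted labels. There is a continuous map $q$ from $\cL_I\subset\T^n$ to $K$: it sends the point with parameters $(y,w)$ to the point $y$ of the smallest face containing it, labelled by $w$.

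On each face, $u_w$ is determined modulo $1$ by the labels of the vertices. Hence the projection $(y,z_1):\cL_I\to\T^{d+1}$ has the form $G\circ q$, for a continuous map $G:K\to\T^{d+1}$.

We claim that $G^*[dz_1\wedge dy_{\hat\imath}]=0$ in $H^d(K;\R)$. Let $\sum_\varsigma t_\varsigma\,\varsigma$ be a real cellular $d$-cycle, where each $\varsigma$ is a labelled copy of $[0,1]^d$. For each $l$, the faces $\{y_l=1\}$ cancel the faces $\{y_l=0\}$. Therefore, for any real function $\phi$ of the labels, the sum
$$\sum_\varsigma t_\varsigma\,\phi(\mbox{label of $\varsigma$ at the vertex $j$})$$
does not depend on $j\in\{0,1\}^d$. The integral of $dz_1\wedge dy_{\hat\imath}$ on $G(\varsigma)$ is $\int_{[0,1]^d}\partial_iu_w$. This is a convex combination, with fixed weights, of the values of $\Delta_iH_w$ at the vertices with $j_i=0$. Using Lemma \ref{height}(i), we find that the integral on the cycle is
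$$\sum_\varsigma t_\varsigma\,(\Delta_iH)^\varsigma(0)=\sum_l\sum_\varsigma t_\varsigma\big((W^i_l)^\varsigma(e_l)-(W^i_l)^\varsigma(0)\big)=0,$$
where the superscript means that the values are read from the labels of $\varsigma$. This proves the claim.

A finite cell complex is a Euclidean neighborhood retract (Corollary A.10 in [Ha02]). So $q$ extends continuously to a neighborhood $U_I$. If $U_I$ is small, then $G\circ q$ is close to the projection $(y,z_1)$ on $U_I$, hence homotopic to it. Thus $dz_1\wedge dy_{\hat\imath}$ is exact on $U_I$.
\end{proof}

\subsection{The metric}
We may assume that the sets $U_I$ are disjoint. Write $dx_J=d\eta_{IJ}$ on $U_I$ for $J\ne I$, and take $\zeta_I\in C^\infty_c(U_I)$ equal to $1$ near $\cL_I$. The closed periodic forms
$$\omega_J:=dx_J-\sum_{I\ne J}d(\zeta_I\eta_{IJ})$$
satisfy $\omega_J=dx_J$ near $\cL_J$, and $\omega_J=0$ near $\cL_I$ for $I\ne J$.

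By Lemma \ref{lamination}, the slope of $\cL_I$ has a concave modulus of continuity of the form $\inf_\alpha C_\alpha t^\alpha$. McShane's formula extends each of its entries to $\T^n$ with the same modulus. We call the extension $A_I$. With a smooth partition of unity, we build a metric $g_0$ on $\T^n$ which equals
$$\sum_idy_i^2+\sum_l\Big(dz_l-\sum_i(A_I)_{li}\,dy_i\Big)^2$$
near $\cL_I$, for each $I$. There, $dx_I$ has norm one, and it restricts to the area form on the leaves.

Let $\cL=\bigcup_I\cL_I$. Let $f(x)$ be the largest of the $g_0$-norms at $x$ of the forms $\sum_J\pm\,\omega_J$, so that $f=1$ on $\cL$. Our metric is
$$g:=\big(f+\dist(\cdot,\cL)\big)^{2/d}g_0.$$
It is positive definite and of class $C^{0,\alpha}$ for all $\alpha<1$. Its area integrand satisfies
\begin{equation}\label{calib}
\Phi(x,\xi)\ge\sum_J|\omega_J(\xi)|+\dist(x,\cL)\,|\xi|_{g_0}.
\end{equation}
Since $g=g_0$ on $\cL$, the part of a leaf of $\cL_I$ lying over a cube of side $\rho$ has energy exactly $\rho^d$.

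\begin{lemma}\label{stair}
Let $Q$ be an oriented plane and $\ell=\sum_J|dx_J(\vec Q)|$. There are integral currents $S^R$ with $\partial S^R=\partial\cur{D_R}$ and $\F(S^R)\le(\ell+o(1))R^d$ as $R\to+\infty$.
\end{lemma}

\begin{proof}
Fix $\rho$ and $R$. We first deform $D_R$ into the $d$-skeleton of the grid $\rho\Z^n$. For $\e\in(0,1)$, let
$$E_\e=[0,\e\rho]+\rho\Z,\qquad\phi(t)=\frac1\e\int_0^t\mathbf 1_{E_\e}.$$
Then $|\phi(t)-t|\le\rho$, and $\phi(t)\in\rho\Z$ for $t\notin E_\e$. For $a$ uniformly distributed in $[0,\rho]^n$, we set
$$G_a(x)=\big(\phi(x_1+a_1),\dots,\phi(x_n+a_n)\big).$$
Let $Z_a$ be the current swept by $\partial\cur{D_R}$ under the affine homotopy from the identity to $G_a$.

The matrix $DG_a(x)$ is diagonal. Its diagonal entries are independent and nonnegative, and have expectation one. The same holds along the homotopy, and $|G_a(x)-x|\le2\sqrt n\rho$. Bounding the norm of a multivector by the sum of the absolute values of its components, we obtain
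\begin{equation}\label{average}
\mathbf E\big[\M(G_{a\#}\cur{D_R})+\Lambda\M(Z_a)\big]\le\ell R^d+C\rho R^{d-1},
\end{equation}
with $C$ independent of $\e$, $\rho$ and $R$.

For almost every $a$, no point of $D_R+a$ has more than $d$ coordinates in $\rho\Z$, and no point of $\partial D_R+a$ has more than $d-1$. By compactness, the same holds with $E_\e$ in place of $\rho\Z$, with probability tending to one as $\e\to0$. In that event, $G_a$ maps $D_R$ into the $d$-skeleton and $\partial D_R$ into the $(d-1)$-skeleton. Then $G_{a\#}\cur{D_R}$ is an integer combination of $d$-faces, by the Constancy Theorem. For small $\e$, we can choose such an $a$ for which the bracket in \eqref{average} is at most $\ell R^d+C\rho R^{d-1}+1$.

Now consider a $d$-face of the grid, parallel to the coordinates in $I$. By Lemma \ref{height}(ii), some leaf of $\cL_I$ stays within distance $o(\rho)$ from it over the whole face, as $\rho\to+\infty$. We replace the face by this piece of leaf, together with the ruled surface joining the two boundaries. The leaves are uniformly Lipschitz, so the energy of the replacement is at most $(1+\eta(\rho))\rho^d$, with $0\le\eta(\rho)\to0$.

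Doing this for every face, and adding $Z_a$ with the appropriate sign, we get a current with boundary $\partial\cur{D_R}$ and energy at most
$$(1+\eta(\rho))\big(\ell R^d+C\rho R^{d-1}+1\big).$$
It remains to take $\rho=\sqrt R$.
\end{proof}

\subsection{Conclusion}
Suppose that $T$ is a plane-like entire minimizer for $g$, at bounded distance from $Q$. We orient $Q$ so that $p_\#T=m\cur Q$ with $m\ge0$. Choose signs $s_J\in\{-1,1\}$ with $s_J\,dx_J(\vec Q)\ge0$, and let $\omega=\sum_Js_J\omega_J$. By \eqref{calib}, $\omega\le\Phi$.

By the growth assumption and slicing, there is a sequence $R\to+\infty$ along which $T^R:=T\res p^{-1}(D_R)$ is integral and $\M(\partial T^R)=O(R^{d-1})$. Applying the affine homotopy between the identity and $p$ to $\partial T^R$, we obtain integral currents $E^R$ with
$$\partial T^R=\partial\big(m\cur{D_R}+E^R\big),\qquad\M(E^R)=O(R^{d-1}).$$
By \eqref{compare} and Lemma \ref{stair},
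\begin{equation}\label{upper}
\F(T^R)\le\F(mS^R+E^R)\le m\ell R^d+o(R^d).
\end{equation}
In view of Lemma \ref{density}, this forces $m\ne0$.

The form $\omega$ differs from $\sum_Js_J\,dx_J$ by the differential of a smooth periodic form. Hence, by Stokes' Theorem,
$$T^R(\omega)=m\int_{D_R}\omega+E^R(\omega)=m\ell R^d+O(R^{d-1}).$$
Together with \eqref{upper}, this gives $\delta_T(p^{-1}(D_R))=o(R^d)$. Lemma \ref{limit} now yields a nonzero cycle $T'$, at bounded distance from $Q$, with $\delta_{T'}=0$. By \eqref{calib}, $\spt T'\subset\cL$, and
\begin{equation}\label{positive}
s_I\,dx_I(\vec T')=\Phi(x,\vec T')>0\qquad\mbox{$\|T'\|$-almost everywhere on $\cL_I$.}
\end{equation}

Take a leaf which meets $\spt T'$, say the leaf of $\cL_I$ with parameters $(w,v)$. Let $V$ be a compact open neighborhood of $(w,v)$ in $X\times\Z^{n-d}$, and let $\cL_V$ be the union of the corresponding leaves. By Lemma \ref{lamination}, $\cL_V$ is open and closed in $\cL$. Hence $T'\res\cL_V$ is a nonzero cycle. The projection on the coordinates $y=x_I$ is proper on $\cL_V$, and by \eqref{positive} this cycle has nonzero degree. So $\spt T'$ meets $\cL_V$ over every $y\in\R^d$. Letting $V$ shrink to $(w,v)$, we conclude that $\spt T'$ contains the whole leaf.

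This leaf is therefore at bounded distance from $Q$. Since $\Psi_w$ grows sublinearly, $Q$ must be the plane $\{z=0\}$. But then $u_w$ is bounded, which is false. This contradiction proves Theorem \ref{none}.

\section{Proof of Theorem \ref{smooth}}

We use a skew product over a Liouville rotation, as in [Fu61], and a metric which calibrates its orbits, as in [HL82].

Write $x=(y,z)\in\R^d\times\R^{n-d}$ in the standard coordinates and let $P=\{z=0\}$. Choose $\gamma\in\R$ and integers $p_j$ and $0<q_1<q_2<\dots$ such that the numbers $\e_j=q_j\gamma-p_j$ satisfy $0<|\e_{j+1}|<|\e_j|\le e^{-q_j}$. The function
$$f(y_1,z_1)=\sum_{j\ge1}j\,\e_j\cos\big(2\pi(q_jz_1-p_jy_1)\big)$$
is smooth and periodic. Let $g$ be the metric for which the forms
$$dy_1,\dots,dy_d,\quad dz_1-\gamma\,dy_1,\quad dz_2-f\,dy_1,\quad dz_3,\dots,dz_{n-d}$$
are orthonormal. Set $G_a(t)=\int_0^tf(s,a+\gamma s)\,ds$. The graphs
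$$z_1=a+\gamma y_1,\qquad z_2=b+G_a(y_1),\qquad z_3,\dots,z_{n-d}\mbox{ constant}$$
foliate $\R^n$. We have $|dy(\xi)|\le|\xi|_g$, with equality only if $\xi$ is tangent to a leaf. In particular, $\kappa(P)=1$.

No leaf is at bounded distance from a plane. Otherwise $|G_a(t)-ct|\le B$ for some $a$, $c$, $B$ and all $t$. Consider
$$\lim_{L\to+\infty}\frac1L\int_0^L\big(G_a'(t)-c\big)e^{-2\pi\sqrt{-1}\,\e_jt}\,dt.$$
By the uniformly convergent series for $f$, its modulus is $j|\e_j|/2$. By integration by parts, its modulus is at most $2\pi|\e_j|B$. This is impossible for large $j$.

Suppose now that $T$ is asymptotically flat, satisfies \eqref{opt}, and is plane-like. The plane from which it stays at bounded distance must be its asymptotic plane $Q$. Let $\omega=\pm\,dy$, with the sign chosen so that $\omega(\vec Q)=J(P,Q)$. Then
$$0\le\lim_{R\to+\infty}R^{-d}\delta_T(p^{-1}(D_R))=\theta-mJ(P,Q)=(1-m)J(P,Q)\le0.$$
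By Lemma \ref{limit}, there is a nonzero cycle $T'$, at bounded distance from $Q$, which is tangent to the leaves and oriented by $\omega$.

In the coordinates $(y,a,b,z_3,\dots,z_{n-d})$, this cycle is $\pm\,\partial_{y_1}\wedge\dots\wedge\partial_{y_d}$ times a nonnegative measure. Testing $\partial T'=0$ with the forms $\varphi\,dy_{\hat\imath}$, we see that the measure is invariant under translations in $y$. Hence $\spt T'$ contains a whole leaf, which is a contradiction. This proves Theorem \ref{smooth}.

\bigskip

{\footnotesize
\section*{References}

\begin{itemize}

\item[{[AFP00]}] Ambrosio, L.; Fusco, N.; Pallara, D. -- {\em Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\item[{[AP98]}] Anderson, J. E.; Putnam, I. F. -- {\em Topological invariants for substitution tilings and their associated $C^*$-algebras}, Ergodic Theory Dynam. Systems 18 (1998), 509--537.

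\item[{[B89]}] Bangert, V. -- {\em On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 95--138.

\item[{[B90]}] Bangert, V. -- {\em Minimal geodesics}, Ergodic Theory Dynam. Systems 10 (1990), 263--286.

\item[{[B98]}] Bangert, V. -- {\em Existence of a complex line in tame almost complex tori}, Duke Math. J. 94 (1998), 29--40.

\item[{[CC95]}] Caffarelli, L. A.; C\'ordoba, A. -- {\em Uniform convergence of a singular perturbation problem}, Comm. Pure Appl. Math. 48 (1995), 1--12.

\item[{[CL01]}] Caffarelli, L. A.; de la Llave, R. -- {\em Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001), 1403--1441.

\item[{[F74]}] Federer, H. -- {\em Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974), 351--407.

\item[{[FF60]}] Federer, H.; Fleming, W. H. -- {\em Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

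\item[{[Fu61]}] Furstenberg, H. -- {\em Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961), 573--601.

\item[{[HL82]}] Harvey, R.; Lawson, H. B. -- {\em Calibrated foliations (foliations and mass-minimizing currents)}, Amer. J. Math. 104 (1982), 607--633.

\item[{[Ha02]}] Hatcher, A. -- {\em Algebraic topology}, Cambridge University Press, 2002.

\item[{[H32]}] Hedlund, G. A. -- {\em Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932), 719--739.

\item[{[K02]}] Kallenberg, O. -- {\em Foundations of modern probability}, second edition, Springer, 2002.

\item[{[LM64]}] de Leeuw, K.; Mirkil, H. -- {\em A priori estimates for differential operators in $L_\infty$ norm}, Illinois J. Math. 8 (1964), 112--124.

\item[{[MU17]}] Marks, A. S.; Unger, S. T. -- {\em Borel circle squaring}, Ann. of Math. 186 (2017), 581--605.

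\item[{[MNS26]}] Marques, F. C.; Neves, A.; Sun, A. -- {\em Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376.

\item[{[Ma91]}] Mather, J. N. -- {\em Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991), 169--207.

\item[{[M86]}] Moser, J. -- {\em Minimal solutions of variational problems on a torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986), 229--272.

\item[{[M95]}] Moser, J. -- {\em On the persistence of pseudo-holomorphic curves on an almost complex torus}, Invent. Math. 119 (1995), 401--442.

\item[{[NZ79]}] Nguyen, X. X.; Zessin, H. -- {\em Ergodic theorems for spatial processes}, Z. Wahrsch. Verw. Gebiete 48 (1979), 133--158.

\item[{[S83]}] Simon, L. -- {\em Lectures on geometric measure theory}, Proc. Centre Math. Anal. 3, Australian National University, 1983.

\item[{[Z88]}] Zworski, M. -- {\em Decomposition of normal currents}, Proc. Amer. Math. Soc. 102 (1988), 831--839.

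\end{itemize}
}

\end{document}
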